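\documentclass[reqno]{amsart}
\usepackage{amssymb,mathrsfs,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\jb}[1]{\langle#1\rangle}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\wh}{\widehat}
\newcommand{\nl}{\mathrm{nl}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Landau damping of a condensate]{Landau damping of a Bose--Einstein condensate and absence of shocks in the semiclassical limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

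\begin{document}
\begin{abstract}
A homogeneous Bose--Einstein condensate, coupled by local interactions to a collisionless thermal cloud, is shown to be asymptotically stable in dimensions $d\geq3$ under a Penrose condition. For small perturbations of finite regularity, the sound waves decay like $t^{-d}$ and the cloud scatters, with bounds independent of the Planck constant. The semiclassical limit is justified for all times. The limit system couples the inviscid compressible Euler equations to a Vlasov equation and includes the frictionless thick spray model. Although it has no dissipation, its small irrotational solutions never form shocks.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Gross--Pitaevskii--Hartree system}
A condensate immersed in a collisionless cloud is described by a wave function $\Phi$ and a density matrix $\gamma$ on $L^2(\R^d)$, which solve
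\begin{equation}\label{GPH}
\begin{cases}
i\hbar\p_t\Phi=\big(-\frac{\hbar^2}2\Delta+V_1(|\Phi|^2,\rho_\gamma)\big)\Phi,\\[2pt]
i\hbar\p_t\gamma=\big[-\frac{\hbar^2}2\Delta+V_2(|\Phi|^2,\rho_\gamma),\gamma\big].
\end{cases}
\end{equation}
Here $\rho_\gamma(x)=\gamma(x,x)$, and $V_1,V_2$ are smooth real functions. Fix $n_0>0$ and a Schwartz function $g>0$. After subtracting constants, $V_1$ and $V_2$ vanish at $(n_0,\int g)$. Then $\Phi=\sqrt{n_0}$ and $\gamma_g=(2\pi\hbar)^dg(-i\hbar\nabla)$ form a steady state.

Perturbations are described by the real variables
\[
a=\log\frac{|\Phi|^2}{n_0},\qquad u=\hbar\im\frac{\nabla\Phi}{\Phi},\qquad f=W[\gamma-\gamma_g],\qquad\rho=\int f\,d\xi,
\]
where $W[Q](x,\xi)=(2\pi\hbar)^{-d}\int e^{-i\xi\cdot y/\hbar}Q(x+\frac y2,x-\frac y2)\,dy$ is the Wigner transform. Let $p(a,\rho)$ and $q(a,\rho)$ denote $V_1$ and $V_2$ in these variables. While $\Phi$ does not vanish, \eqref{GPH} becomes
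\begin{equation}\label{sys}
\begin{cases}
\p_ta+u\cdot\nabla a+\dv u=0,\\
\p_tu+u\cdot\nabla u+\nabla p=\hbar^2\nabla\big(\frac14\Delta a+\frac18|\nabla a|^2\big),\qquad\operatorname{curl}u=0,\\
\p_tf+\xi\cdot\nabla_xf+\Theta[q](g+f)=0.
\end{cases}
\end{equation}
With $\wh f(k,\eta)=\iint e^{-ik\cdot x-i\eta\cdot\xi}f\,dx\,d\xi$, the operator $\Theta=\Theta_\hbar$ is given by
\begin{equation}\label{Theta}
\wh{\Theta[q]f}(k,\eta)=\frac1{(2\pi)^d}\int\wh q(\ell)\,s_\hbar(\ell\cdot\eta)\,\wh f(k-\ell,\eta)\,d\ell,\qquad s_\hbar(\tau)=\frac2\hbar\sin\frac{\hbar\tau}2.
\end{equation}
The value $\hbar=0$ is included by setting $s_0(\tau)=\tau$. Then $\Theta_0[q]=-\nabla q\cdot\nabla_\xi$, and \eqref{sys} is an Euler--Vlasov system.

Write $p=p_1a+p_2\rho+p^\nl$ and $q=q_1a+q_2\rho+q^\nl$, with quadratic remainders. It is assumed throughout that
\begin{equation}\label{signs}
p_1>0\qquad\text{and}\qquad p_2q_1>0.
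\end{equation}
The following models satisfy \eqref{signs}. In each of them $n=|\Phi|^2$.
\begin{enumerate}[label=(\roman*)]
\item $V_1=V_2=n+\rho_\gamma$. Then $|\Phi\rangle\langle\Phi|+\gamma$ solves the Hartree equation with contact interaction, near the state whose momentum distribution is $g$ plus a Dirac mass at the origin.
\item $V_1=n+2\rho_\gamma$, $V_2=2n+2\rho_\gamma$. This is the Hartree--Fock model of a partially condensed gas underlying \cite{ZNG}.
\item $V_1=n+b\rho_\gamma$, $V_2=bn$, with $b\ne0$. This is a Bose--Fermi mixture.
\item $\hbar=0$, $V_1=h(n/\alpha)$, $V_2=\Pi(n/\alpha)$, where $\alpha=1-b\int(g+f)\,d\xi>0$, $b>0$ and $sh'(s)=\Pi'(s)>0$. This is the frictionless \emph{thick spray} model for an irrotational gas with pressure $\Pi$ and volume fraction $\alpha$.
\end{enumerate}

\begin{definition}[Penrose condition]\label{defP}
For $\im\zeta\geq0$, $r\geq0$ and $\omega\in\mathbb S^{d-1}$, set
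\[
m(\zeta,r,\omega)=\int_0^\infty e^{i\zeta\tau}s_r(\tau)\,\wh g(\tau\omega)\,d\tau,\qquad c=\sqrt{p_1+r^2/4}.
\]
The steady state satisfies the Penrose condition if, for all such $(\zeta,r,\omega)$,
\begin{equation}\label{Penrose}
1+q_2m\neq0\qquad\text{and}\qquad\mathscr D:=(c^2-\zeta^2)(1+q_2m)-p_2q_1m\neq0.
\end{equation}
\end{definition}

The condition does not involve $\hbar$. By Proposition~\ref{radial}, it holds in cases (i) and (iv) for \emph{every} radial $g>0$. In cases (ii) and (iii), for radial $g$, it reduces to an explicit static inequality.

\subsection{Existing results}
The damping of sound in a condensate by thermal particles was computed at the linear level by Sz\'epfalusy and Kondor \cite{SK} and by Pitaevskii and Stringari \cite{PS}. The question addressed here is whether it persists for the nonlinear dynamics.

Without a condensate, asymptotic stability for the Hartree equation goes back to Lewin and Sabin \cite{LS}. It was extended in \cite{CHP2,CdS,Ha,BHS}, and to the Hartree--Fock equation with small exchange term in \cite{NY}. These results are for fixed $\hbar$. Smith \cite{Sm1} obtained phase mixing uniformly in $\hbar$, building on the classical theorem of Bedrossian, Masmoudi and Mouhot \cite{BMM}, and deduced a uniform-in-time semiclassical limit in \cite{Sm2}. Both papers require the Fourier transform of the interaction to decay. For contact interactions, Han-Kwan and Rousset constructed local solutions of the limiting Vlasov equation \cite{HR1} and justified the limit locally in time \cite{HR2}. None of these stability theorems allows a Dirac mass in the steady state. In fact, for $\hbar>0$, the uniform Penrose bound used in \cite{Sm1} fails in case (i): the dielectric function $1+m+n_0/(r^2/4-\zeta^2)$ is $O(1/r)$ at $\zeta=c$.

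Without a cloud, Gustafson, Nakanishi and Tsai \cite{GNT} proved scattering for the three-dimensional Gross--Pitaevskii equation at fixed $\hbar$. Its semiclassical limit is the compressible Euler system \cite{Gr}, in which arbitrarily small smooth irrotational data develop singularities \cite{Si,CM}. Global Sobolev bounds uniform in $\hbar$ are therefore false for the condensate alone. Coupled Bose--Fermi systems have been studied at large times near vacuum \cite{Ca,HX}.

For thick sprays, linear damping of sound was found by Buet, Despr\'es and Fournet \cite{BDF} and studied further by Bian, Despr\'es, Fournet and Grenier \cite{BDFG}. The nonlinear theory of Ertzbischoff and Han-Kwan \cite{EH} is local in time and uses viscosity. No nonlinear damping theorem appears to be available for any of the models (i)--(iv).

The starting point of the proof is the idea of \cite{Sm1}. In the variables \eqref{Theta}, the Hartree nonlinearity obeys the same bounds and the same energy cancellation as the Vlasov nonlinearity, while the boundedness of the sine gains a factor $\jb{\hbar k}$. Here sound is damped at the rate $|k|/\jb{\hbar k}^2$. At low frequency this absorbs the derivative loss that causes shocks. At high frequency the rate degenerates, and the gain of $\jb{\hbar k}$ is what closes the coupled estimates. Two further ingredients are needed: a damping estimate that retains the sign of the work done by the forcing (Proposition~\ref{damping}), and a comparison of the perturbed and free responses of the cloud without loss of derivatives (Proposition~\ref{averaging}).

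\subsection{Quantum weights and norms}
Set $M=\lceil(d+1)/2\rceil$, $T=1+t$, $r=\hbar|k|$ and $\jb x=(1+|x|^2)^{1/2}$. An unlabelled norm is an $L^2$ norm. Let $\widetilde f(k,\xi)$ be the Fourier transform in $x$ alone.

\begin{definition}[Weights and norms]
Let $\xi_\pm=\xi\pm\hbar k/2$. The letters $P,P'$ range over the operators that multiply $\widetilde f$ by $\xi_+^\beta\xi_-^{\beta'}$, with $|\beta|,|\beta'|\leq M$. Define
\[
\lambda=L\jb r^2+T|k|,\qquad w_j=\jb r^{M-1}\lambda^j,\qquad\Lambda=\jb r^2+|k|+|Tk+\eta|,
\]
and, for integers $j\geq0$,
\[
|f|_j=\sum_P\norm{\Lambda^j\wh{Pf}(t,k,\cdot)}_{L^2_\eta},\qquad e_j(t,k)=w_j\big(\jb r|\wh a|+|\wh u|\big)+|f|_j,\qquad E_j(t)=\norm{e_j(t,\cdot)}.
\]
\end{definition}

The constant $L\geq1$ is fixed in Proposition~\ref{damping}; changing it gives equivalent norms. The operators $P$ place momentum weights on both sides of the density matrix, as in \cite{CHP1}. Both $P$ and $\Lambda$ commute with free transport.

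\subsection{Main result}
\begin{theorem}[Nonlinear Landau damping]\label{main}
Let $d\geq3$, let $\sigma\geq2d$ be an integer and set $N=\sigma+11$. Assume \eqref{signs} and \eqref{Penrose}. There exist $\ep_0,C>0$, depending only on $d,\sigma,n_0,g,V_1,V_2$, with the following property. For every $\hbar\in[0,1]$ and all real initial data with $\operatorname{curl}u=0$ and
\begin{equation}\label{data}
E_N(0)+\norm{e_\sigma(0,\cdot)}_{L^\infty}\leq\ep\leq\ep_0,
\end{equation}
the system \eqref{sys} has a unique global solution with $E_N$ locally bounded. For $t\geq0$ it satisfies:
\begin{itemize}
\item Regularity: $E_N(t)\leq C\ep\jb t^{1/16}$.
\item Damping: for almost every $k$,
\begin{equation}\label{T1}
|\wh a(t,k)|+|\wh u(t,k)|+|\wh\rho(t,k)|\leq\frac{C\ep}{(1+|k|+t|k|)^\sigma}.
\end{equation}
\item Scattering: there is a function $f_\infty$ such that
\begin{equation}\label{T2}
\norm{f(t,x+t\xi,\xi)-f_\infty(x,\xi)}_{H^{\sigma-2M-1}}\leq C\ep\jb t^{-d/2}.
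\end{equation}
\end{itemize}
\end{theorem}

A small multiple of any fixed Schwartz datum satisfies \eqref{data} for all $\hbar\in[0,1]$ simultaneously. The Hausdorff--Young inequality turns \eqref{T1} into the following statement.

\begin{corollary}[Physical-space decay]\label{physical}
For $2\leq s\leq\infty$ and integers $0\leq j<\sigma-d$,
\[
\norm{\nabla^j(a,u,\rho)(t)}_{L^s}\lesssim\ep\jb t^{-j-d(1-1/s)}.
\]
In particular, no vortex forms when $\hbar>0$ and no shock forms when $\hbar=0$.
\end{corollary}

\begin{corollary}[Semiclassical limit for all times]\label{limit}
Suppose that one datum satisfies \eqref{data} both for some $\hbar\in(0,1]$ and for $\hbar=0$. The corresponding solutions satisfy
\[
\norm{(a^\hbar,u^\hbar,f^\hbar)(t)-(a^0,u^0,f^0)(t)}\lesssim\ep\min\{\hbar^2\jb t^{1/16},\hbar^{48/25}\},\qquad t\geq0.
\]
\end{corollary}

\begin{remark}
The $L^2$ norm of $(a,u)$ tends to zero, so the sound is absorbed and not merely dispersed. This distinguishes the mechanism from the dispersive suppression of shocks in the Euler--Poisson system \cite{Guo}. The cloud may have arbitrarily low density, although $\ep_0$ depends on it.
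\end{remark}

\begin{remark}
The theorem does not cover vorticity, nonlocal interactions, or distributions $g$ that are singular at the origin. The thermal distributions of models (ii)--(iv) are positive Schwartz functions.
\end{remark}

\subsection{Fourier and Wigner preliminaries}
Implicit constants are independent of $\hbar$, $t$ and $k$. Write $w=w_N$ and $E=E_N$. The same letter denotes a weight and its Fourier multiplier. The definitions give
\begin{equation}\label{weights}
\jb\eta^{-1}\lesssim\frac{\Lambda(k,\eta)}{\lambda(k)}\lesssim\jb\eta,\qquad\Lambda(k,\eta)\lesssim\lambda(\ell)+\Lambda(k-\ell,\eta),\qquad|\eta|\leq T\Lambda(k-\ell,\eta).
\end{equation}

\begin{lemma}\label{kinetic}
For $0\leq j\leq N$, and any functions $f(x,\xi)$ and $q(x)$,
\begin{align}
\jb rw_j|\wh f(k,0)|+w_j|\nabla_\eta\wh f(k,0)|&\lesssim\sum_P\norm{\jb\eta^{-2}\Lambda^j\wh{Pf}}_{L^2_\eta},\label{trace}\\
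\norm{\jb\eta^2\Lambda^j\wh{P\Theta[q]g}}_{L^2_\eta}&\lesssim|k|w_j|\wh q(k)|,\label{source}\\
\big|\wh{P\Theta[q]f}-\wh{\Theta[q]Pf}\big|&\lesssim\sum_{P'}\int|\ell|w_0(\ell)|\wh q(\ell)|\,|\wh{P'f}(k-\ell,\eta)|\,d\ell,\label{Pcomm}\\
\Lambda^j|\wh{P\Theta[q]f}|&\lesssim\sum_{P'}\int w_{j+1}(\ell)|\wh q(\ell)|\,(\Lambda^{j+1}|\wh{P'f}|)(k-\ell,\eta)\,d\ell.\label{crude}
\end{align}
\end{lemma}
\begin{proof}
Let $\varpi^2=\sum_PP^2\sim\jb{\xi_+}^{2M}\jb{\xi_-}^{2M}$. Then $\wh f(k,0)=\sum_P\int(P\widetilde f)\,P\varpi^{-2}\,d\xi$, and every $\xi$-derivative of $P\varpi^{-2}$ is $O(\varpi^{-1})$. The larger of $\jb{\xi_\pm}$ is at least a multiple of $\jb r+|\xi|$, and $M>d/2$. Hence $P\varpi^{-2}$ and $\xi P\varpi^{-2}$ have $H^{j+2}_\xi$ norms $O(\jb r^{-M})$ and $O(\jb r^{1-M})$. Duality and \eqref{weights} give \eqref{trace}.

The partial Fourier transform of $\Theta[q]g$ is $i\wh q\,(g(\xi_-)-g(\xi_+))/\hbar$. After multiplication by $P$, the difference quotient has $H^{j+2}_\xi$ norm $O(|k|\jb r^{M-1})$. For $r\leq1$ this follows by writing it as an average of $-k\cdot\nabla g$. For $r\geq1$, each of its two terms is $O(\jb r^M/\hbar)$. This proves \eqref{source}.

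The partial Fourier transform of $\Theta[q]f$ is
\[
\frac i{(2\pi)^d\hbar}\int\wh q(\ell)\big[\widetilde f(k-\ell,\xi-\tfrac{\hbar\ell}2)-\widetilde f(k-\ell,\xi+\tfrac{\hbar\ell}2)\big]\,d\ell.
\]
At the two arguments of $\widetilde f$, the pair $(\xi_+,\xi_-)$ becomes $(\xi_+-\hbar\ell,\xi_-)$ and $(\xi_+,\xi_-+\hbar\ell)$, respectively. The binomial expansion of $P$ produces between $1$ and $M$ factors $\hbar\ell$ in each remainder term, which gives \eqref{Pcomm}. For $\hbar=0$ this is the Leibniz rule. Finally, \eqref{crude} follows from \eqref{Pcomm}, \eqref{weights} and $|s_\hbar(\tau)|\leq|\tau|$.
\end{proof}

\begin{lemma}\label{products}
Let $\phi,\psi$ be functions of $x$, let $0\leq j<N$ and let $i\in\{-1,0,1\}$. Then
\begin{align}
\norm{w_j\wh\phi}_{L^1}&\lesssim T^{-d/2}\norm{w_{j+M}\wh\phi},\label{L1}\\
\norm{w_j\wh{\phi\nabla\psi}}+\norm{[w,\phi]\nabla\psi}&\lesssim T^{-d/2}\norm{w\wh\phi}\norm{w\wh\psi},\label{prod2}\\
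\norm{w_j\wh{\phi\nabla\psi}}_{L^\infty}&\lesssim\norm{w\wh\phi}\norm{w_{j+1}\wh\psi},\label{prodinf}\\
\norm{|k|^{-1/2}\jb r^iw\,\wh{\phi\nabla\psi}}&\lesssim T^{-1}\norm{\jb r^{\max(i,0)}w\wh\phi}\big(\norm{|k|^{1/2}\jb r^iw\wh\psi}+\norm{w\wh\psi}\big).\label{prodhalf}
\end{align}
If $\phi$ is a smooth function of $(a,\rho)$ vanishing at the origin, and $\norm{(a,\rho)}_{L^\infty}$ is small, then
\begin{equation}\label{Moser}
\norm{\jb r^iw_j\wh\phi}\lesssim\norm{\jb r^iw_j(\wh a,\wh\rho)}\lesssim E_j,\qquad i\in\{0,1\},\quad j\leq N.
\end{equation}
\end{lemma}
\begin{proof}
Since $\norm{\lambda^{-M}}\lesssim T^{-d/2}$, Cauchy--Schwarz gives \eqref{L1}. The weights $w_j$ are radial and nondecreasing, with $|k||\nabla w_j|\lesssim w_j$. Therefore
\[
w_j(k)\lesssim w_j(\ell)+w_j(k-\ell),\qquad|w(k)-w(k-\ell)||k-\ell|\lesssim|\ell|w(k-\ell)+w(\ell)|k-\ell|.
\]
Young's inequality yields \eqref{prod2} and \eqref{prodinf}.

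In \eqref{prodhalf}, the region $|k|\leq1/T$ contributes $O(T^{-(d-1)/2}\norm\phi\norm{\nabla\psi})$. Elsewhere the weight is comparable to $\mu=(|k|+1/T)^{-1/2}\jb r^iw$, which satisfies
\[
\mu(k)\lesssim\lambda(\ell)\mu(k-\ell)+\lambda(k-\ell)\mu(\ell),\qquad\mu\leq T^{1/2}\jb r^iw.
\]
Young's inequality and \eqref{L1} then give \eqref{prodhalf}.

In \eqref{Moser}, the square of the weight is comparable to a polynomial in $|k|^2$ with nonnegative coefficients. It suffices to apply Moser's inequality $\norm{\nabla^l\phi}\lesssim\norm{\nabla^l(a,\rho)}$ to each monomial, and then \eqref{trace}.
\end{proof}

\subsection{Bootstrap scheme}
Set $\delta=1/16$. On an interval $[0,t_*]$, define
\[
\norm v_X=\sup_{t\leq t_*}T^{-\delta}\norm{v(t)},\qquad\norm v_Y=\sup_{t\leq t_*}T^{-\delta}\Big(\int_0^t\norm{v(s)}^2\,ds\Big)^{1/2}.
\]
The same notation is used for scalar functions of time. The damping is measured by
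\[
D(t)^2=\int|k|w^2\big(|\wh a|^2+\jb r^{-2}|\wh u|^2+\jb r^2|\wh\rho|^2\big)\,dk.
\]
A solution is called smooth if every $E_j$ is locally bounded.

\begin{proposition}[Bootstrap]\label{bootstrap}
There is a constant $C_*\geq1$ such that the following holds for every $K\geq1$, provided $\ep$ is small enough in terms of $K$. Let $\hbar\in(0,1]$. If a smooth solution on $[0,t_*]$ satisfies \eqref{data} and
\begin{equation}
\norm E_X\leq K\ep,\qquad\norm D_Y\leq K\ep,\tag{B}\label{B}
\end{equation}
then, on this interval,
\begin{align}
\norm E_X&\leq C_*\ep,\tag{I1}\label{I1}\\
\norm D_Y&\leq C_*\ep,\tag{I2}\label{I2}\\
E_{N-M-1}(t)&\leq C_*\ep,\tag{I3}\label{I3}\\
\norm{e_\sigma(t,\cdot)}_{L^\infty}&\leq C_*\ep.\tag{I4}\label{I4}
\end{align}
Neither $C_*$ nor the smallness threshold depends on $\hbar$ or $t_*$.
\end{proposition}

The proof occupies Sections~\ref{seclinear}--\ref{seccloud}. There $K^3\ep\leq1$, and implicit constants do not depend on $K$.

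\subsection{Deduction of Theorem~\ref{main} for $\hbar>0$}
At fixed $\hbar>0$, the system \eqref{GPH} is semilinear for $\Phi-\Phi(0)\in H^{2N+M}$ and $|f|_N\in L^2_k$. Indeed, \eqref{trace} places $\rho$ in $H^{2N+M}$. Moreover, \eqref{Pcomm} and $|s_\hbar|\leq2/\hbar$ show that $\Theta[q]$ is bounded on the second space when $q\in H^{2N+M}$. The usual contraction argument gives local existence, uniqueness, continuous dependence and persistence of regularity. The solution continues while $E$ is bounded and $\norm{(a,\rho)}_{L^\infty}$ is small.

Smooth truncation in $(k,\eta)$ preserves \eqref{data} up to a constant, so the data may be taken smooth. Choose $K=2C_*$. Under \eqref{B}, estimate \eqref{L1} gives $\norm{(a,\rho)}_{L^\infty}\lesssim K\ep$. By continuity and Proposition~\ref{bootstrap}, the solution is global and \eqref{I1}--\eqref{I4} hold for all time. Estimate \eqref{T1} follows from \eqref{I4} and \eqref{trace}.

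For scattering, let $j=\sigma-2M-1$. By \eqref{I4}, \eqref{trace} and \eqref{Moser}, $\norm{w_{\sigma-M}\wh q}\lesssim\ep T^{-d/2}$. Since $\Lambda(t,k,\eta-tk)\gtrsim1+|k|+|\eta|$, estimates \eqref{source}, \eqref{crude} and \eqref{L1} imply
\[
\norm{\p_t[f(t,x+t\xi,\xi)]}_{H^j}\lesssim T^{-1}\norm{w_{j+1}\wh q}+\norm{w_{j+1}\wh q}_{L^1}E\lesssim\ep T^{-1-d/2}+\ep^2T^{\delta-d}.
\]
Integration over $[t,\infty)$ proves \eqref{T2}. The case $\hbar=0$ and Corollary~\ref{limit} are treated in Section~\ref{seclimit}.

\section{Linearised phase mixing}\label{seclinear}

\subsection{The Volterra system}
Suppose that $\p_tf+\xi\cdot\nabla_xf=-\Theta[q]g$ and $f(0)=0$. Duhamel's formula shows that the density has Fourier transform $-\mathscr K*\wh q$, where $*$ denotes convolution on $[0,t]$ and
\begin{equation}\label{kernel}
\mathscr K(t,k)=s_\hbar(t|k|^2)\,\wh g(tk),\qquad|\mathscr K(t,k)|\lesssim\frac{|k|}{\jb r\jb{tk}^{N+2}}.
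\end{equation}
Fix $k\neq0$, let $\omega=k/|k|$, and set $y=(y_1,y_2)=(c\,\wh a,\,i\omega\cdot\wh u)$. Since $u$ is irrotational and $c\sim\jb r$, one has $|y|\sim\jb r|\wh a|+|\wh u|$. The linearised equations, with forcing terms $F=(F_1,F_2)$ and $H$, are
\begin{equation}\label{lin}
\begin{cases}
\p_ty_1+c|k|y_2=F_1,\\
\p_ty_2-c|k|y_1-p_2|k|\wh\rho=F_2,\\
\wh\rho+\mathscr K*(q_1\wh a+q_2\wh\rho)=H.
\end{cases}
\end{equation}
They imply
\begin{equation}\label{linenergy}
\tfrac12\p_t|y|^2=p_2|k|\re(\wh\rho\,\overline{y_2})+\re(F\cdot\overline y).
\end{equation}

\subsection{The Penrose condition}
The function $m$ is continuous, holomorphic for $\im\zeta>0$, and $O(\jb r^{-1})$. Integration by parts shows that it tends to zero as $|\zeta|\to\infty$, uniformly for bounded $r$. Under \eqref{Penrose}, compactness therefore gives
\begin{equation}\label{chi}
|1+q_2m|\gtrsim1,\qquad\chi:=\frac{p_2q_1m}{1+q_2m}=O(\jb r^{-1}).
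\end{equation}
Let $g_\omega(v)$ be the integral of $g$ over the hyperplane $\omega\cdot\xi=v$. Then
\begin{equation}\label{Plemelj}
m=\int_\R\frac{h_r(v)}{v-\zeta}\,dv,\qquad h_r(v)=\frac{g_\omega(v-r/2)-g_\omega(v+r/2)}r,\qquad h_0=-g_\omega'.
\end{equation}
For real $\zeta$, the Plemelj formula gives $\im m=\pi h_r(\zeta)$.

\begin{proposition}\label{radial}
Let $g$ be radial and $q_2\geq0$. Then \eqref{Penrose} holds if and only if
\[
c^2+(c^2q_2-p_2q_1)\,m(0,r,\omega)>0\qquad\text{for all }r\geq0.
\]
In particular, it holds whenever $p_1q_2\geq p_2q_1$. It also holds for every sufficiently small positive multiple of $g$.
\end{proposition}
\begin{proof}
The formula $g_\omega(v)=|\mathbb S^{d-2}|\int_{|v|}^\infty g(s)(s^2-v^2)^{(d-3)/2}s\,ds$ shows that $g_\omega'(v)<0$ for $v>0$. Hence $h_r$ is odd and positive on $(0,\infty)$, and
\[
m=\int_0^\infty\frac{2vh_r(v)}{v^2-\zeta^2}\,dv.
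\]
If $\re\zeta\ne0$, then $\im m$ is nonzero with the sign of $\re\zeta$. Thus $1+q_2m\neq0$ and $\im(\zeta^2+\chi)\neq0$, so $\mathscr D\neq0$.

If $\zeta=is$ with $s\geq0$, then $m$ and $\chi$ are positive and decreasing in $s$. The function $c^2+s^2-\chi$ increases to infinity, and has no zero exactly when it is positive at $s=0$. This is the stated inequality. The last assertions follow because $m(0,r,\omega)$ is positive, bounded and linear in $g$.
\end{proof}

In cases (i) and (iv), $p_1q_2=p_2q_1$, so no further restriction on the radial distribution is needed.

\subsection{Linear damping in $L^2_t$}
No absolute value is taken in the first term on the right-hand side below. This will allow the nonlinear energy cancellation to be used after integration in $k$.

\begin{proposition}\label{damping}
There are constants $L,C_0,C>0$, independent of $k$, $t$ and $\hbar$, such that for $0\leq j\leq N$, every solution of \eqref{lin} with $F=F'+F''$ satisfies
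\begin{equation}\label{dampingest}
\begin{split}
|w_jy|^2(t)&+\int_0^t|k|w_j^2\big(\jb r^{-2}|y|^2+\jb r^2|\wh\rho|^2\big)\,ds\leq C_0\re\int_0^tw_j^2F\cdot\overline y\,ds\\
&+C\bigg[|w_jy|^2(0)+\int_0^tw_j^2\Big(\frac{|F'|^2}{|k|\jb r^2}+|k|\jb r^2|H|^2\Big)ds+\Big(\int_0^tw_j|F''|\,ds\Big)^2\bigg].
\end{split}
\end{equation}
\end{proposition}
\begin{proof}
The estimate is first proved with $w_j$ replaced by $1$. Rescaling time, with $r$ held fixed, reduces to $|k|=1$.

\emph{Step 1: Fourier--Laplace transform.} Extend $F',F'',H$ by zero after time $t$, and continue the solution to $[0,\infty)$. Denote by $\mathsf y,\mathsf R,\mathsf F,\mathsf H$ the transforms $\int_0^\infty e^{i\zeta s}(\cdot)\,ds$ of $y,\wh\rho,F,H$. For large $\im\zeta$,
\begin{equation}\label{matrix}
p_2\mathsf R=-\frac\chi c\mathsf y_1+\frac{p_2\mathsf H}{1+q_2m},\qquad
\begin{pmatrix}-i\zeta&c\\-c+\chi/c&-i\zeta\end{pmatrix}\mathsf y=\mathsf S:=y(0)+\mathsf F+\Big(0,\frac{p_2\mathsf H}{1+q_2m}\Big).
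\end{equation}
The determinant is $\mathscr D/(1+q_2m)$. By \eqref{Penrose}, the inverse matrix is holomorphic in the upper half-plane and $O(\jb\zeta^{-1})$ on its closure, uniformly for bounded $r$. The Paley--Wiener theorem gives $y,\wh\rho\in L^2(0,\infty)$ and extends \eqref{matrix} to real $\zeta$. The equations then imply $y(s)\to0$ as $s\to\infty$.

\emph{Step 2: a pointwise inequality.} There is a constant $C_1>0$ such that, for all $r$ and all real $\zeta$,
\begin{equation}\label{pointwise}
|\mathsf y|^2\leq C_1c\,\re(\chi\mathsf y_1\overline{\mathsf y_2})+C\jb{|\zeta|-c}^{-2}|\mathsf S|^2.
\end{equation}
Suppose first that $r\geq r_0$, with $r_0$ large, and $||\zeta|-c|\leq1$. Then $||\zeta|-r/2|\leq2$. The marginals $g_\omega$ are uniformly positive on $[-2,2]$ and tend uniformly to zero at infinity. Hence \eqref{Plemelj} and \eqref{signs} give
\[
\zeta\im\chi=\frac{\pi p_2q_1\zeta h_r(\zeta)}{|1+q_2m|^2}\gtrsim1.
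\]
The first row of the matrix equation reads $c\mathsf y_2=i\zeta\mathsf y_1+\mathsf S_1$. Consequently,
\[
|\mathsf y_2|\lesssim|\mathsf y_1|+|\mathsf S|,\qquad c\,\re(\chi\mathsf y_1\overline{\mathsf y_2})=\zeta\im\chi\,|\mathsf y_1|^2+\re(\chi\mathsf y_1\overline{\mathsf S_1}).
\]
This proves \eqref{pointwise} in the first case and fixes $C_1$.

In all other cases, $|\mathsf y|\lesssim\jb{|\zeta|-c}^{-1}|\mathsf S|$. For $r\leq r_0$ this is Step 1. For $r\geq r_0$ and $||\zeta|-c|\geq1$, the matrix is an $O(r^{-2})$ perturbation of a normal matrix with eigenvalues $-i(\zeta\pm c)$. Since $c|\chi|\lesssim1$, inequality \eqref{pointwise} follows on enlarging $C$.

\emph{Step 3: return to the time variable.} Divide \eqref{pointwise} by $c^2$ and use the first identity in \eqref{matrix}. Young's inequality gives, for a fixed $C_2>0$,
\[
\jb r^{-2}|\mathsf y|^2+\jb r^2|\mathsf R|^2\leq-C_2p_2\re(\mathsf R\overline{\mathsf y_2})+C\frac{|y(0)+\mathsf F|^2}{\jb r^2\jb{|\zeta|-c}^2}+C\jb r^2|\mathsf H|^2.
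\]
Integrate in $\zeta$, using Plancherel's theorem and bounding the transform of $F''$ by $\norm{F''}_{L^1}$. By \eqref{linenergy},
\[
-p_2\re\int_0^\infty\wh\rho\,\overline{y_2}\,ds=\tfrac12|y(0)|^2+\re\int_0^tF\cdot\overline y\,ds.
\]
This bounds the integral on the left of \eqref{dampingest}. Integrating \eqref{linenergy} over $[0,t]$ then bounds $|y(t)|^2$.

\emph{Step 4: the weight.} Return to general $k$. With constants independent of $L$,
\begin{equation}\label{wdot}
0\leq\p_tw_j\leq\frac{N|k|}{L\jb r^2}w_j,\qquad0\leq w_j(t)-w_j(s)\lesssim\frac{\jb{(t-s)k}^N}Lw_j(s)\quad(s\leq t).
\end{equation}
The pair $(w_jy,w_j\wh\rho)$ solves \eqref{lin} with forcing terms
\[
w_jF+(\p_tw_j)y\qquad\text{and}\qquad w_jH-[w_j,\mathscr K*](q_1\wh a+q_2\wh\rho).
\]
Apply the unweighted estimate, placing $(\p_tw_j)y$ in $F'$. By \eqref{wdot}, \eqref{kernel} and Young's inequality, the additional terms are at most $C/L$ times the integral on the left of \eqref{dampingest}. They are absorbed once $L$ is large.
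\end{proof}

\begin{corollary}[Linearised phase mixing]\label{linearmixing}
Suppose that the first two equations of \eqref{lin} hold with $\rho=\int f\,d\xi$, where
\[
\p_tf+\xi\cdot\nabla_xf+\Theta[q_1a+q_2\rho]g=R.
\]
Then, for $j\leq N$ and $k\neq0$,
\[
\sup_{s\leq t}e_j(s,k)\lesssim I:=e_j(0,k)+\int_0^t\big(w_j|F|+|R|_j\big)\,ds.
\]
\end{corollary}
\begin{proof}
The inequality $\int_\R|k|\jb{\eta-sk}^{-2}\,ds\leq\pi$ implies
\[
\int_\R|k|\norm{\jb\eta^{-1}v(\eta+sk)}_{L^2_\eta}^2ds\leq\pi\norm v^2,\qquad\Big\lVert\int_0^tG(s,\eta+(t-s)k)\,ds\Big\rVert_{L^2_\eta}^2\leq\frac\pi{|k|}\int_0^t\norm{\jb\eta G}^2ds.
\]
Split $f$ into the free solution with datum $f(0)$ and source $R$, and the response to $-\Theta[q_1a+q_2\rho]g$. The density of the first part is the term $H$ in \eqref{lin}. The first inequality, Minkowski's inequality and \eqref{trace} give $\int_0^t|k|\jb r^2w_j^2|H|^2\,ds\lesssim I^2$.

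Proposition~\ref{damping} with $F''=F$ bounds the left-hand side of \eqref{dampingest} by a multiple of $I^2+I\sup_{s\leq t}|w_jy|$, and hence by a multiple of $I^2$. The second inequality and \eqref{source} then control the second part of $f$.
\end{proof}

\subsection{Bootstrap improvements \eqref{I3} and \eqref{I4}}
Introduce the complex velocity $z=u-\frac{i\hbar}2\nabla a$. The first two equations of \eqref{sys} give
\begin{equation}\label{zeq}
\p_tz+z\cdot\nabla z+\nabla p=\tfrac{i\hbar}2\Delta z.
\end{equation}
The nonlinear solution satisfies the equations of Corollary~\ref{linearmixing} with
\begin{equation}\label{Fdef}
F_1=-c\,\wh{u\cdot\nabla a},\qquad F_2=-i\omega\cdot\big(\re(z\cdot\nabla z)+\nabla p^\nl\big)^{\wedge},\qquad R=-\Theta[q^\nl]g-\Theta[q]f.
\end{equation}
Note that $\frac\hbar2\nabla(u\cdot\nabla a)=-\im(z\cdot\nabla z)$. Therefore $|F|$ and $|k||\wh{q^\nl}|$ are bounded by finite sums of terms $|\wh{\phi\nabla\psi}|$. In each term, $\psi$ is a component of $(a,\rho,z,\overline z)$, and $\phi$ is either such a component or a smooth function of $(a,\rho)$ vanishing at the origin.

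Let $j=N-M-1$. By Lemmas~\ref{kinetic} and~\ref{products}, the $L^2_k$ norm of $w_j|F|+|R|_j$ is $O(T^{-d/2}E^2)$. Corollary~\ref{linearmixing} and Minkowski's inequality yield
\[
E_j(t)\lesssim\ep+K^2\ep^2\int_0^\infty(1+s)^{2\delta-d/2}\,ds\lesssim\ep,
\]
which is \eqref{I3}.

The same lemmas bound the $L^\infty_k$ norm of $w_\sigma|F|+|R|_\sigma$ by a multiple of $E\norm{w_{\sigma+1}(\wh a,\wh\rho,\wh z)}$. In particular, $Z:=\sup_{t\leq t_*}\norm{e_\sigma}_{L^\infty}$ is finite by Corollary~\ref{linearmixing}. Split the frequencies at $\lambda=T^{1/8}$. On the lower part $|k|\leq T^{-7/8}$, while on the upper part $w_{\sigma+1}\leq T^{-10/8}w$. Thus
\[
\norm{w_{\sigma+1}(\wh a,\wh\rho,\wh z)}\lesssim ZT^{1/8-7d/16}+K\ep T^{\delta-10/8}\leq(Z+K\ep)T^{-19/16}.
\]
Corollary~\ref{linearmixing} now gives $Z\lesssim\ep+K\ep(Z+K\ep)\int_0^\infty(1+s)^{-9/8}\,ds$, and \eqref{I4} follows.

\section{Energy estimates on the condensate}\label{seccondensate}

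\subsection{Control of the forcing}
Write $p_a,p_\rho$ for the partial derivatives of $p$ along the solution. Applying \eqref{prodhalf} with $i=-1,0,1$, respectively, and using \eqref{Moser} gives
\begin{equation}\label{forcing}
\norm{|k|^{-1/2}\jb r^{-1}wF}+\norm{|k|^{1/2}w\wh{q^\nl}}+\norm{|k|^{-1/2}\jb rw\big((p_\rho-p_2)\nabla\rho\big)^\wedge}\lesssim T^{-1}E(D+E).
\end{equation}
By \eqref{B}, the $Y$ norm of the right-hand side is $O(K^2\ep^2)$.

\subsection{Control of the work}
A direct estimate of the first term on the right of \eqref{dampingest} would lose a factor $\jb r^2$. The loss is avoided by weighting the energy with the density, a device from the theory of Euler--Korteweg systems \cite{BDD,BDS}.

\begin{lemma}\label{work}
Under \eqref{B}, the quantity $J(t)=(2\pi)^{-d}\re\int_0^t\int w^2F\cdot\overline y\,dk\,ds$ satisfies $|J(t)|\lesssim K^3\ep^3T^{2\delta}$.
\end{lemma}
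\begin{proof}
Write $a_w=wa$, and similarly for $u,z,\rho$. Let $\dot w=\p_tw$ and
\[
\mathcal H_0=\frac12\int\big(p_1a_w^2+|z_w|^2\big)\,dx,\qquad\mathcal H=\frac12\int e^a\big(p_aa_w^2+|z_w|^2\big)\,dx.
\]
By \eqref{L1}, $|\mathcal H-\mathcal H_0|\lesssim T^{-d/2}E^3$. Plancherel's theorem turns \eqref{linenergy} into
\begin{equation}\label{H0}
\frac{dJ}{dt}=\frac{d\mathcal H_0}{dt}+p_2\int u_w\cdot\nabla\rho_w-\int\big(p_1a_w\,\dot wa+\re(\overline{z_w}\cdot\dot wz)\big).
\end{equation}
Apply $w$ to the continuity equation and to \eqref{zeq}. Since $z=u-\frac{i\hbar}2\nabla a$,
\begin{align*}
(\p_t+u\cdot\nabla)a_w+\dv u_w&=\dot wa+R_1,\\
(\p_t+u\cdot\nabla)z_w-\tfrac{i\hbar}2e^{-a}\dv(e^a\nabla z_w)+p_a\nabla a_w+p_2\nabla\rho_w&=\dot wz-w\big((p_\rho-p_2)\nabla\rho\big)+R_2.
\end{align*}
Here $R_1=-[w,u]\cdot\nabla a$ and $R_2=-[w,z]\cdot\nabla z-[w,p_a-p_1]\nabla a$. Both have norm $O(T^{-d/2}E^2)$ by \eqref{prod2}.

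In $d\mathcal H/dt$, the second-order term makes no contribution, because it is skew-adjoint on $L^2(e^a\,dx)$. Since $\p_te^a+\dv(e^au)=0$, the transport and acoustic terms contribute
\[
\frac12\int e^aa_w^2\,(\p_t+u\cdot\nabla)p_a+\int a_wu_w\cdot\nabla(e^ap_a).
\]
This is $O(T^{-d/2}E^3)$. Indeed, $\p_t\rho=-\dv\int\xi f\,d\xi$, so \eqref{trace}, \eqref{L1} and the continuity equation bound all first derivatives of $(a,\rho)$ in $L^\infty$ by a multiple of $T^{-d/2}E$. Comparison with \eqref{H0} gives
\begin{align*}
\frac d{dt}(J-\mathcal H_0+\mathcal H)={}&-p_2\int(e^a-1)u_w\cdot\nabla\rho_w+\int(e^ap_a-p_1)a_w\,\dot wa+\re\int(e^a-1)\overline{z_w}\cdot\dot wz\\
&-\int e^au_w\cdot w\big((p_\rho-p_2)\nabla\rho\big)+O(T^{-d/2}E^3).
\end{align*}
Let $\nu=(|k|+1/T)^{1/2}\jb r^{-1}$. By \eqref{wdot} and the definition of $D$,
\[
\norm{\nu(a_w,z_w)}\lesssim D+T^{-1/2}E,\qquad\norm{\nu^{-1}(\nabla\rho_w,\dot wa,\dot wz)}\lesssim D.
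\]
Moreover, $\nu(k)\lesssim\lambda(\ell)\nu(k-\ell)$. Hence multiplication by $e^a-1$ or $e^ap_a-p_1$ has operator norm $O(T^{-d/2}E)$ for the norm $\norm{\nu\,\cdot\,}$. Estimating the four integrals by duality, and using \eqref{forcing} for the last, gives
\[
\Big|\frac d{dt}(J-\mathcal H_0+\mathcal H)\Big|\lesssim T^{-1}E(D+E)(D+T^{-1/2}E)\lesssim T^{-1/2}ED^2+T^{-3/2}E^3.
\]
The lemma follows by integration and \eqref{B}.
\end{proof}

\section{Energy estimates on the density matrix}\label{seccloud}

\subsection{Averaging along the perturbed flow}
Local interactions provide no smoothing, so half a derivative must be gained by velocity averaging along the perturbed flow. The argument uses positive commutators, as in the averaging lemmas of Jabin, Lin and Tadmor \cite{JLT} and Ars\'enio and Lerner \cite{AL}. The time-dependent weights are in the spirit of Alinhac \cite{Al}.

Let $\mathcal T=\p_t-k\cdot\nabla_\eta$, and let $\mathcal V$ be the operator $\wh f\mapsto\wh{\Theta[q]f}$. For real $q$, it is skew-adjoint on $L^2_k$ for each $\eta$; this is the cancellation used in \cite{Sm1}. Define
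\begin{equation}\label{Bdef}
B^2=T^{-1}\big(1+|k|\jb{\eta/T}^{-2}\big),\qquad\text{so that}\qquad B^{-1}\lesssim T^{1/2}\min\{1,\jb k^{-1/2}\jb{\eta/T}\}.
\end{equation}

\begin{proposition}\label{averaging}
Let $\hbar\in[0,1]$, and let $q$ be real with $T\norm{\jb{Tk}^6\wh q}_{L^1}\leq\kappa$ on $[0,t_*]$, where $\kappa$ is sufficiently small. Suppose that
\[
(\mathcal T+\mathcal V)v=G+R,\qquad\mathcal Tv^{\rm L}=G,\qquad v^{\rm L}(0)=0.
\]
Assume that $v(0),G,R$ are bounded in $L^2$ after multiplication by $(1+|k|+|\eta|)^2$. Then, with $\mathcal G=\norm{|k|^{-1/2}\jb\eta^2G}_Y$,
\begin{align}
\norm v_X+\norm{|k|^{1/2}\jb\eta^{-1}v}_Y&\lesssim\norm{v(0)}+\norm{B^{-1}R}_Y+\mathcal G,\label{av1}\\
\norm{|k|^{1/2}\jb\eta^{-2}(v-v^{\rm L})}_Y&\lesssim\norm{v(0)}+\norm{B^{-1}R}_Y+\kappa\mathcal G.\label{av2}
\end{align}
\end{proposition}
\begin{proof}
The qualitative assumption is propagated by both equations and justifies the computations below. Set
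\[
A=T|k|-|Tk+\eta|-\frac{|\eta|}{2T},\qquad\Xi=|k|+\frac{|\eta|}{T^2}.
\]
Since $\mathcal T(Tk+\eta)=0$,
\begin{equation}\label{A}
\mathcal TA\geq\tfrac12\Xi,\qquad|A|\leq2|\eta|,\qquad|A(k,\eta)-A(k-\ell,\eta)|\leq2T|\ell|.
\end{equation}
Let $\theta(s)=\jb s^2$ for $s\leq0$ and $\theta(s)=\jb s^{-2}$ for $s\geq0$. Define
\[
\mu_0(s)=1+\int_s^\infty\frac{d\tau}{\jb\tau^2},\qquad\mu_1(s)=\int_s^\infty\theta(\tau)\,d\tau,\qquad\mu_2(s)=\int_s^\infty\frac{\min\{1,\theta(\tau)\}}{\jb\tau^2}\,d\tau.
\]
Considering the two half-lines separately shows that
\begin{equation}\label{mus}
|\mu_i'(s+s')|\lesssim\jb{s'}^4|\mu_i'(s)|,\qquad\frac{\mu_1^2}{|\mu_1'|}\lesssim\jb s^4,\qquad\frac{\mu_2^2}{|\mu_2'|}\lesssim\theta,\qquad|\mu_2'|\geq\jb s^{-4}.
\end{equation}

\emph{Step 1: the weighted energy inequality.} Let $\Omega=\mu_i(A)$ and $b^2=|\mu_i'(A)|$. By \eqref{A} and \eqref{mus},
\[
\mathcal T\Omega\leq-\tfrac12\Xi b^2,\qquad|\Omega(k,\eta)-\Omega(k-\ell,\eta)|\lesssim\jb{T\ell}^5b(k,\eta)b(k-\ell,\eta).
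\]
Also $|s_\hbar(\ell\cdot\eta)|\leq T\jb{T\ell}|\eta|/T^2$. For any function $V$, skew-adjointness and Young's inequality in $k$ give
\[
2|\re\jb{\Omega\mathcal VV,V}|=|\jb{[\Omega,\mathcal V]V,V}|\lesssim\kappa\iint\Xi b^2|V|^2.
\]
For small $\kappa$, it follows that
\begin{equation}\label{ghost}
\frac d{dt}\iint\Omega|V|^2+\frac14\iint\Xi b^2|V|^2\leq2\iint\Omega|V||(\mathcal T+\mathcal V)V|.
\end{equation}
The same computation applies to $\Omega=\mu_0(A/T)$ with $b^2=T^{-1}\jb{A/T}^{-2}$. Differentiation of $1/T$ adds at most $T^{-1}\norm V^2$ to the right-hand side, because $|s\mu_0'(s)|\leq1$.

\emph{Step 2: proof of \eqref{av1}.} Use the bounded weight $\mu_0(A)+c_1\mu_0(A/T)$, with $0<c_1\leq1$. Step 1, the bound $|A|\leq2|\eta|$ and Cauchy--Schwarz yield
\begin{multline*}
\norm{v(t)}^2+\int_0^t\big(\norm{|k|^{1/2}\jb\eta^{-1}v}^2+c_1\norm{Bv}^2\big)\,ds\\
\lesssim\norm{v(0)}^2+c_1\int_0^t\frac{\norm v^2}{1+s}\,ds+\int_0^t\big(\norm{|k|^{-1/2}\jb\eta G}^2+c_1^{-1}\norm{B^{-1}R}^2\big)\,ds.
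\end{multline*}
The second term on the right is at most $c_1(2\delta)^{-1}T^{2\delta}\norm v_X^2$. Dividing by $T^{2\delta}$, taking the supremum and fixing $c_1$ small proves \eqref{av1}.

\emph{Step 3: proof of \eqref{av2}.} Let $v_1$ solve $(\mathcal T+\mathcal V)v_1=R$ with $v_1(0)=v(0)$. It is controlled by \eqref{av1} with $G=0$. The remainder $v_2=v-v^{\rm L}-v_1$ vanishes initially and solves $(\mathcal T+\mathcal V)v_2=-\mathcal Vv^{\rm L}$.

Apply \eqref{ghost} to $v^{\rm L}$ with the weight $\mu_1(A)$ and no potential, and to $v_2$ with the weight $\mu_2(A)$. Cauchy--Schwarz and \eqref{mus} give
\begin{align*}
\int_0^t\iint\Xi\,\theta(A)|v^{\rm L}|^2&\lesssim\int_0^t\iint|k|^{-1}\jb\eta^4|G|^2,\\
\int_0^t\iint|k|\jb\eta^{-4}|v_2|^2&\lesssim\int_0^t\iint\Xi^{-1}\theta(A)|\mathcal Vv^{\rm L}|^2.
\end{align*}
Finally,
\[
\theta(A(k,\eta))\lesssim\jb{T\ell}^4\theta(A(k-\ell,\eta)),\qquad|s_\hbar(\ell\cdot\eta)|^2\leq T^2\jb{T\ell}^2\,\Xi(k,\eta)\,\Xi(k-\ell,\eta).
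\]
Young's inequality therefore bounds the right-hand side of the second estimate by a multiple of $\kappa^2$ times the left-hand side of the first. This proves \eqref{av2}.
\end{proof}

\subsection{Control of the transport and reaction terms}
Return to the solution in Proposition~\ref{bootstrap}. By \eqref{L1}, \eqref{Moser} and \eqref{I3}, its potential satisfies the assumption of Proposition~\ref{averaging} with $\kappa\lesssim\ep$. Let $f^{\rm L}$ solve
\[
\p_tf^{\rm L}+\xi\cdot\nabla_xf^{\rm L}=-\Theta[q]g,\qquad f^{\rm L}(0)=0,
\]
and let $\rho^{\rm L}$ be its density. For each $P$, the proposition applies with
\[
v=\Lambda^N\wh{Pf},\qquad v^{\rm L}=\Lambda^N\wh{Pf^{\rm L}},\qquad G=-\Lambda^N\wh{P\Theta[q]g},\qquad R=\mathcal Vv-\Lambda^N\wh{P\Theta[q]f}.
\]
Estimates \eqref{source} and \eqref{forcing} give
\begin{equation}\label{Gbound}
\mathcal G\lesssim\norm{|k|^{1/2}w\wh q}_Y\lesssim\norm D_Y+K^2\ep^2.
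\end{equation}

The term $R$ is split into transport and reaction parts, as in \cite{BMM,Sm1}. Write $\Lambda'=\Lambda(k-\ell,\eta)$, and note that $|\Lambda-\Lambda'|\leq2T|\ell|+\hbar^2|\ell|(|k|+|k-\ell|)$. Suppose that $\lambda(\ell)\leq\Lambda'$. Using $|s_\hbar(\ell\cdot\eta)|\leq T|\ell|\Lambda'$ for the first term and $|s_\hbar|\leq2/\hbar$ for the second gives
\[
|\Lambda^N-(\Lambda')^N||s_\hbar(\ell\cdot\eta)|\lesssim\lambda(\ell)^2(\Lambda')^N.
\]
If instead $\lambda(\ell)>\Lambda'$, then $\Lambda\lesssim\lambda(\ell)$. Together with \eqref{Pcomm}, these bounds imply
\begin{equation}\label{Rsplit}
|R|\lesssim\sum_{P'}\int|\wh q(\ell)|\big[w_2(\ell)(\Lambda')^N+T|\ell|w(\ell)\Lambda'\big]|\wh{P'f}(k-\ell,\eta)|\,d\ell.
\end{equation}
By \eqref{L1}, the transport part contributes $O(T^{(1-d)/2}E^2)$ to $\norm{B^{-1}R}$.

For the reaction part, \eqref{Bdef} and \eqref{weights} give $B^{-1}\lesssim T^{1/2}\jb\ell^{-1/2}(\Lambda')^{3/2}$. Moreover, $\norm{\Lambda^{-M}}_{L^2_k}\lesssim T^{-d/2}$ uniformly in $\eta$. For any function $\alpha\geq0$, Young's inequality therefore gives
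\begin{equation}\label{reaction}
\begin{split}
\Big\lVert B^{-1}\int T|\ell|\alpha(\ell)\,(\Lambda|\wh{P'f}|)(k-\ell,\eta)\,d\ell\Big\rVert&\lesssim T^{3/2}\norm{|k|^{1/2}\alpha}\,\norm{\Lambda^3\wh{P'f}}_{L^2_\eta L^1_k}\\
&\lesssim T^{(3-d)/2}\norm{|k|^{1/2}\alpha}\,E_{M+3}.
\end{split}
\end{equation}
Take $\alpha=w|\wh q|$. Since $d\geq3$, and $E_{M+3}\lesssim\ep$ by \eqref{I3},
\begin{equation}\label{Rbound}
\norm{B^{-1}R}_Y\lesssim K^2\ep^2.
\end{equation}

\subsection{Bootstrap improvements \eqref{I1} and \eqref{I2}}
The nonlinear solution satisfies \eqref{lin} with $F$ as in \eqref{Fdef} and
\[
H=\wh\rho-\wh{\rho^{\rm L}}-\mathscr K*\wh{q^\nl}.
\]
The difference of densities is controlled by \eqref{trace}, \eqref{av2}, \eqref{Gbound} and \eqref{Rbound}. The convolution is controlled by \eqref{kernel}, \eqref{wdot} and \eqref{forcing}. Thus
\[
\norm{|k|^{1/2}\jb rwH}_Y\lesssim\ep+K^2\ep^2.
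\]
Integrate \eqref{dampingest} in $k$, with $j=N$ and $F'=F$. Lemma~\ref{work} and \eqref{forcing} yield
\[
\norm{wy}_X^2+\norm D_Y^2\lesssim\ep^2+K^3\ep^3+K^4\ep^4\lesssim\ep^2.
\]
This proves \eqref{I2} and the condensate part of \eqref{I1}. Now \eqref{Gbound} improves to $\mathcal G\lesssim\ep$, so \eqref{av1} and \eqref{Rbound} give the remaining part of \eqref{I1}. Proposition~\ref{bootstrap} is proved.

\section{The semiclassical limit}\label{seclimit}

\subsection{Stability of the limit system}
Let $E_j^0$ denote the norm $E_j$ with $\hbar=0$.

\begin{lemma}\label{stability}
There is $\ep_1>0$ with the following property. Let $(a,u,f)$ and $(a',u',f')$ solve \eqref{sys} with $\hbar=0$ on $[0,t_*]$, with additional gradient sources in the second equation and additional sources in the third. Let $F^*$ and $R^*$ be the differences of these sources. If both solutions satisfy $E^0_{M+6}\leq\ep_1$, then the $E_0^0$ norm $\underline E$ of their difference obeys
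\[
\norm{\underline E}_X\lesssim I:=\underline E(0)+\norm{F^*}_{L^1_tL^2}+\sum_P\norm{T^{1/2}PR^*}_{L^2_tL^2}.
\]
\end{lemma}
\begin{proof}
Denote differences by an underline, and set
\[
Z_1=\norm{(\underline a,\underline u)}_X+\norm{|\nabla|^{1/2}(\underline a,\underline u,\underline\rho)}_Y,\qquad Z=Z_1+\norm{\underline E}_X.
\]
Each of $\underline{p^\nl}$, $\underline{q^\nl}$, $|u|^2-|u'|^2$ and $u\underline a$ is a sum of products $\phi\psi$. Here $\psi$ is a component of $(\underline a,\underline u,\underline\rho)$, and $\norm{\lambda\wh\phi}_{L^1}\lesssim\ep_1T^{-d/2}$ by \eqref{L1} and \eqref{Moser}. Since $|k|^{1/2}\leq|\ell|^{1/2}+|k-\ell|^{1/2}$, it follows that $\norm{|\nabla|^{1/2}(\phi\psi)}_Y\lesssim\ep_1Z$. In addition,
\[
u\cdot\nabla a-u'\cdot\nabla a'=\dv(u\underline a)+(\underline u\cdot\nabla a'-\underline a\dv u),
\]
and the last bracket has $L^1_tL^2$ norm $O(\ep_1Z)$. The difference therefore solves \eqref{lin} with $F=F'+F''$, where
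\[
\norm{|k|^{-1/2}F'}_Y+\norm{F''}_{L^1_tL^2}\lesssim I+\ep_1Z.
\]

Apply Proposition~\ref{averaging} to $v=\wh{P\underline f}$, with the potential $q$ of the first solution and $\kappa\lesssim\ep_1$. The source $G$ is the transform of $-P\Theta[\underline q]g$, so $\mathcal G\lesssim Z_1+\ep_1Z$. The source $R$ is the transform of
\[
\Theta[q]P\underline f-P\Theta[q]\underline f-P\Theta[\underline q]f'+PR^*.
\]
By \eqref{Pcomm} and \eqref{reaction} with $\alpha=|\wh{\underline q}|$, one has $\norm{B^{-1}R}_Y\lesssim I+\ep_1Z$. As in the previous section, \eqref{av2}, \eqref{trace} and \eqref{kernel} give $\norm{|k|^{1/2}H}_Y\lesssim I+\ep_1Z$.

Integrate \eqref{dampingest} in $k$, with $j=0$. Since $r=0$, the work term is $O(T^{2\delta}Z_1(I+\ep_1Z))$ directly by Cauchy--Schwarz. Hence $Z_1\lesssim I+\ep_1Z$. Then \eqref{av1} gives $Z\lesssim I+\ep_1Z$, and the last term is absorbed.
\end{proof}

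\subsection{Conclusion of Theorem~\ref{main} and Corollary~\ref{limit}}
Consider a solution already constructed for $\hbar>0$. Expanding $\xi=\xi_\pm\mp\hbar k/2$ shows that $E^0_j\lesssim E_{j+M}$. Since $2M+6\leq N-M-1$, estimate \eqref{I3} gives $E^0_{M+6}\lesssim\ep$ for all time. Reduce $\ep_0$ so that this bound is below $\ep_1/2$.

The solution satisfies the limit system with the sources
\[
F^\hbar=\hbar^2\nabla\big(\tfrac14\Delta a+\tfrac18|\nabla a|^2\big),\qquad R^\hbar=(\Theta_0[q]-\Theta_\hbar[q])(g+f).
\]
For $|\beta|\leq2M$, Taylor's theorem gives
\[
|\p_\eta^\beta(s_\hbar(\ell\cdot\eta)-\ell\cdot\eta)|\lesssim\hbar^2|\ell|^3\jb\eta^3\jb{\hbar\ell}^{2M}.
\]
Using $|k|\leq\lambda/T$, \eqref{weights}, \eqref{L1} and \eqref{I3}, one obtains
\begin{equation}\label{residual}
\norm{F^\hbar}+\sum_{|\beta|\leq2M}\norm{\xi^\beta R^\hbar}\lesssim\hbar^2\big(\ep T^{-3}+\norm{\lambda^{M+3}\wh q}_{L^1}E_3^0\big)\lesssim\hbar^2\ep T^{-3/2}.
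\end{equation}

Given data satisfying \eqref{data} for $\hbar=0$, truncate them to $|k|\leq1/\hbar$. The truncated data satisfy \eqref{data} with parameter $\hbar$, up to a fixed constant, and converge in $E_0^0$. By Lemma~\ref{stability} and \eqref{residual}, the corresponding solutions are Cauchy in $E_0^0$ as $\hbar\to0$, locally uniformly in time. By interpolation they converge in $E^0_{M+5}$, so the limit solves \eqref{sys} with $\hbar=0$. Fatou's lemma transfers \eqref{I1}, \eqref{I3} and \eqref{I4} to the limit. Estimates \eqref{T1} and \eqref{T2} follow from these exactly as before.

For uniqueness, let a second solution have the same data and locally bounded $E_N^0$. The equations show that its $E^0_{M+6}$ norm is continuous. By Lemma~\ref{stability}, it agrees with the first solution as long as this norm is at most $\ep_1$. By continuity it agrees for all time. This completes the proof of Theorem~\ref{main}.

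Under the assumptions of Corollary~\ref{limit}, Lemma~\ref{stability} and \eqref{residual} bound the difference by $C\ep\hbar^2T^\delta$. Let $T_0=\hbar^{-32/25}$. For $T\geq T_0$, the fluid variables of both solutions are $O(\ep T_0^{-3/2})$ in $L^2$ by Corollary~\ref{physical}. By \eqref{T2}, the two kinetic profiles change by $O(\ep T_0^{-3/2})$ after that time. Since free transport preserves the $L^2$ norm, the difference is at all times bounded by
\[
C\ep\big(\hbar^2T_0^{1/16}+T_0^{-3/2}\big)=2C\ep\hbar^{48/25}.
\]
This proves Corollary~\ref{limit}.

\begin{thebibliography}{99}
\bibitem{Al} S. Alinhac, \emph{The null condition for quasilinear wave equations in two space dimensions I}, Invent. Math. 145 (2001).
\bibitem{AL} D. Ars\'enio and N. Lerner, \emph{An energy method for averaging lemmas}, arXiv:2006.16058.
\bibitem{BMM} J. Bedrossian, N. Masmoudi and C. Mouhot, \emph{Landau damping in finite regularity for unconfined systems with screened interactions}, Comm. Pure Appl. Math. 71 (2018).
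\bibitem{BDD} S. Benzoni-Gavage, R. Danchin and S. Descombes, \emph{On the well-posedness for the Euler--Korteweg model in several space dimensions}, Indiana Univ. Math. J. 56 (2007).
\bibitem{BDS} F. B\'ethuel, R. Danchin and D. Smets, \emph{On the linear wave regime of the Gross--Pitaevskii equation}, J. Anal. Math. 110 (2010).
\bibitem{BDFG} D. Bian, B. Despr\'es, V. Fournet and E. Grenier, \emph{Landau damping in mixed hyperbolic-kinetic systems and thick sprays}, preprint (2025).
\bibitem{BHS} A. Borie, S. Hadama and J. Sabin, \emph{Scattering for the positive density Hartree equation}, preprint (2025).
\bibitem{BDF} C. Buet, B. Despr\'es and V. Fournet, \emph{Analog of linear Landau damping in a coupled Vlasov--Euler system for thick sprays}, preprint (2023).
\bibitem{Ca} K. Cavanagh, \emph{Modified scattering for semiclassical Bose--Fermi mixtures}, arXiv:2609.06143.
\bibitem{CHP1} T. Chen, Y. Hong and N. Pavlovi\'c, \emph{Global well-posedness of the NLS system for infinitely many fermions}, Arch. Ration. Mech. Anal. 224 (2017).
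\bibitem{CHP2} T. Chen, Y. Hong and N. Pavlovi\'c, \emph{On the scattering problem for infinitely many fermions in dimensions $d\geq3$ at positive temperature}, Ann. Inst. H. Poincar\'e C 35 (2018).
\bibitem{CM} D. Christodoulou and S. Miao, \emph{Compressible flow and Euler's equations}, International Press, 2014.
\bibitem{CdS} C. Collot and A.-S. de Suzzoni, \emph{Stability of steady states for Hartree and Schr\"odinger equations for infinitely many particles}, arXiv:2007.00472.
\bibitem{EH} L. Ertzbischoff and D. Han-Kwan, \emph{On well-posedness for thick spray equations}, preprint (2023).
\bibitem{Gr} E. Grenier, \emph{Semiclassical limit of the nonlinear Schr\"odinger equation in small time}, Proc. Amer. Math. Soc. 126 (1998).
\bibitem{Guo} Y. Guo, \emph{Smooth irrotational flows in the large to the Euler--Poisson system in $\R^{3+1}$}, Comm. Math. Phys. 195 (1998).
\bibitem{GNT} S. Gustafson, K. Nakanishi and T.-P. Tsai, \emph{Scattering theory for the Gross--Pitaevskii equation in three dimensions}, Commun. Contemp. Math. 11 (2009).
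\bibitem{Ha} S. Hadama, \emph{Asymptotic stability of a wide class of steady states for the Hartree equation for random fields}, arXiv:2303.02907.
\bibitem{HR1} D. Han-Kwan and F. Rousset, \emph{Quasineutral limit for Vlasov--Poisson with Penrose stable data}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).
\bibitem{HR2} D. Han-Kwan and F. Rousset, \emph{Semiclassical limit of cubic nonlinear Schr\"odinger equations for mixed states}, preprint (2025).
\bibitem{HX} W. Huang and M. Xie, \emph{Long-time dynamics of Vlasov--Hartree systems across the Coulomb threshold}, arXiv:2608.04402.
\bibitem{JLT} P.-E. Jabin, H.-Y. Lin and E. Tadmor, \emph{Commutator method for averaging lemmas}, arXiv:2003.05047.
\bibitem{LS} M. Lewin and J. Sabin, \emph{The Hartree equation for infinitely many particles, II: Dispersion and scattering in 2D}, Anal. PDE 7 (2014).
\bibitem{NY} T. T. Nguyen and C. You, \emph{Asymptotic stability of Hartree--Fock homogenous equilibria in $\R^d$}, arXiv:2604.18952.
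\bibitem{PS} L. P. Pitaevskii and S. Stringari, \emph{Landau damping in dilute Bose gases}, Phys. Lett. A 235 (1997).
\bibitem{Si} T. C. Sideris, \emph{Formation of singularities in three-dimensional compressible fluids}, Comm. Math. Phys. 101 (1985).
\bibitem{Sm1} M. Smith, \emph{Phase mixing for the Hartree equation and Landau damping in the semiclassical limit}, arXiv preprint (December 2024).
\bibitem{Sm2} M. Smith, \emph{The semiclassical limit from Hartree to Vlasov at positive density: strong uniform-in-time convergence and scattering}, arXiv:2607.22490.
\bibitem{SK} P. Sz\'epfalusy and I. Kondor, \emph{On the dynamics of continuous phase transitions}, Ann. Physics 82 (1974).
\bibitem{ZNG} E. Zaremba, T. Nikuni and A. Griffin, \emph{Dynamics of trapped Bose gases at finite temperatures}, J. Low Temp. Phys. 116 (1999).
\end{thebibliography}
\end{document}
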